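\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{float}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\fomp}{\textsf{Fully Online Matching}\xspace}
\newcommand{\obmp}{\textsf{Online Bipartite Matching}\xspace}
\newcommand{\ranking}{\textsf{Ranking}\xspace}
\newcommand{\wtf}{\textsf{Water-Filling}\xspace}
\newcommand{\ewf}{\textsf{Entropic Water-Filling}\xspace}
\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\pass}{\mathsf{passive}}
\newcommand{\fail}{\mathsf{fail}}

\title{Beating Ranking on General Graphs in the Fully Online Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

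\begin{document}

\maketitle

\begin{abstract}
In fully online matching, every vertex of a general graph arrives online and can be matched until its deadline. Huang et al.~(SODA 2019) showed that fractional water-filling is $2-\sqrt2\approx0.586$-competitive on all graphs, and that the integral ranking algorithm is $\Omega\approx0.567$-competitive on bipartite graphs; both analyses are tight. Integral matching on general graphs has lagged behind. The best known ratio is $0.539$ (Derakhshan and Yu, 2026), and it comes from an analysis of ranking, which cannot exceed $\Omega$.

This paper gives a $0.57$-competitive randomized integral algorithm for general graphs. It is the first algorithm shown to be strictly better than ranking on general graphs, and it also exceeds the best published ratio for bipartite graphs, $0.569$. The analysis uses no alternating paths. It allows arbitrary correlations among the vertices and pays for them with a potential function based on the entropy of the set of matched vertices. The result concerns the competitive ratio only: we give no polynomial time implementation.
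\end{abstract}

\section{Introduction}
\label{sec:intro}

In the \obmp problem of Karp et al.~\cite{KVV90}, integrality costs nothing. The randomized \ranking algorithm and the fractional \wtf algorithm both attain the optimal competitive ratio $1-1/e$.

Huang et al.~\cite{HKTWZZ20} introduced \fomp to model markets, such as ride-sharing, in which everybody comes and goes and the graph need not be bipartite. Every vertex has an arrival and a deadline. An edge becomes known once both endpoints have arrived, which is guaranteed to happen before either deadline. A vertex that is still unmatched at its deadline may be matched to an unmatched neighbor, and then it leaves.

Huang et al.~\cite{HPTTWZ19} determined how the two classic algorithms perform in this model. \wtf has ratio $2-\sqrt2$ on all graphs. On bipartite graphs \ranking has ratio $\Omega\approx0.5671$, where $\Omega e^{\Omega}=1$. Each result relaxes the original problem, by allowing fractions or by forbidding odd cycles. The later improvements~\cite{HTWZ20,HTWZ26}, to $0.599$ for fractional matching and $0.569$ for integral bipartite matching, make the same relaxations.

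For integral matching on general graphs, \ranking has been the only algorithm known to beat $1/2$. Its analysis on bipartite graphs rests on the fact that inserting a vertex never hurts a neighbor, and odd cycles destroy this property. By compensating the vertices that get hurt, Huang et al.~\cite{HKTWZZ20} proved a ratio of $0.521$, which Derakhshan and Yu~\cite{DY26} recently raised to $0.539$. No such argument can pass $\Omega$, because \ranking does no better than $\Omega$ even on bipartite graphs~\cite{HKTWZZ20}.

\subsection{Our Contributions and Techniques}

We design a randomized integral algorithm, \ewf, and prove that it is $0.57$-competitive on general graphs (Theorem~\ref{thm:main}). Thus \ranking is not optimal for \fomp on general graphs. Table~\ref{tab:compare} compares this with previous work.

\begin{table}[H]
\centering
\begin{tabular}{l|cc}
Integral algorithm & Bipartite graphs & General graphs\\ \hline
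\ranking & $0.567$, tight~\cite{HPTTWZ19} & $0.521$~\cite{HKTWZZ20},\ \ $0.539$~\cite{DY26}\\
\textsf{Balanced Ranking} & $0.569$~\cite{HTWZ20} & --\\
\ewf & $\mathbf{0.57}$ & $\mathbf{0.57}$
\end{tabular}
\caption{Competitive ratios for integral \fomp.}
\label{tab:compare}
\end{table}

The guarantee holds against the optimal \emph{fractional} matching. Moreover, like the two classic algorithms, ours looks at an edge only when one endpoint reaches its deadline. No such algorithm, even a fractional one, can beat $2-\sqrt2$~\cite{HPTTWZ19,HTWZ26}. So for this class of algorithms, integrality and odd cycles together cost less than $0.016$. We do not close this remaining gap. Our algorithm maintains a distribution over subsets of vertices, and we also leave open whether its ratio can be attained in polynomial time.

\paragraph{Paying for Correlations with Entropy.}
Define the water-level of a vertex as the probability that it is matched. An integral algorithm can try to balance these levels as \wtf does, but the levels do not determine what it can achieve. Two adjacent vertices of level $1/2$ may never be unmatched together, and many neighbors of low level may all be matched at once.

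We do not try to prevent such correlations. Let $X$ be the indicator vector of the matched vertices. On top of a dual value for each vertex, we keep a reserve proportional to the \emph{total correlation} $\sum_vH(X_v)-H(X)$~\cite{Wat60}. A step that creates correlation pays into the reserve, and a step that suffers from correlation draws on it. The reserve is a global quantity, but the chain rule makes its changes local. To bound them, it suffices to ask how well one can guess, from the state after a step, which neighbor was chosen.

\paragraph{Conditioning on Signals.}
The bound from the chain rule is too weak when nearly all neighbors are matched. If many vertices are too often matched together, however, then learning this event costs little entropy and settles the status of all of them. We therefore let the algorithm draw random \emph{signals} about its own state, and measure water-levels conditioned on the signals so far. It always draws the signal that minimizes the expected potential.

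The two ideas meet in one quantity. A vertex scans its neighbors in a random order and takes the first unmatched one. Let $K$ be the number of matched neighbors that such a scan passes over. The loss in the chain rule grows logarithmically in the expectation of $K$, whereas a signal about $K$ recovers an amount that grows linearly. This reduces the analysis to a short list of inequalities in one variable.

\subsection{Other Related Works}

The best known upper bound for \fomp is $0.6132$, and it holds for fractional algorithms~\cite{HTWZ26}. If an edge must be decided when its later endpoint arrives, the optimal fractional ratio is about $0.526$~\cite{WW15,Tang26}, and integral algorithms can beat $1/2$~\cite{GKMSW19}. Buchbinder et al.~\cite{BNW23} round structured fractional matchings without loss under one-sided arrivals, by maintaining negative correlation.

Several of our ingredients come from earlier work. \textsf{Balanced Ranking}~\cite{HTWZ20} also uses matching probabilities as water-levels, and balances their values \emph{after} the current step through a fixed point. Choosing among unmatched neighbors in proportion to weights appears in online correlated selection~\cite{GHHNYZ21}. Conditioning to reduce correlation, with entropy measuring the progress, is the idea behind global correlation rounding~\cite{BRS11,RT12}. The fact that an optimal signal attains the convex envelope of a function of beliefs is classical~\cite{AM95,KG11}.

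\section{Preliminaries}
\label{sec:prelim}

The instance $G=(V,E)$ is fixed in advance by an oblivious adversary, and $M$ denotes the algorithm's matching. Logarithms are natural, $H$ is Shannon entropy, $h(x)=-x\ln x-(1-x)\ln(1-x)$, and $t^+=\max\{t,0\}$.

We use the randomized primal dual framework~\cite{DJK13}, scaled so that a matched edge is worth $L$.

\begin{lemma}\label{lem:pd}
Suppose that random variables $\alpha_u$ satisfy $\sum_u\alpha_u=L|M|$, that $\E\alpha_u\ge0$ for all $u\in V$, and that $\E\alpha_u+\E\alpha_v\ge T$ for all $(u,v)\in E$. Then $\E|M|$ is at least $T/L$ times the size of any fractional matching.
\end{lemma}

Indeed, $(\E\alpha_u/T)_{u\in V}$ is a fractional vertex cover. Throughout the paper we fix
\[
a=\ln355,\qquad L=2a-\ln12,\qquad T=5.278,\qquad \beta=0.064,\qquad\beta'=0.0438,\qquad s=\ln\tfrac{15}{12}.
\]
Then $L=9.25932\ldots$ and $T/L>0.57$. We also write
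\[
r=a+\beta-T=0.65811\ldots,\qquad \rho=e^{-r}=0.5178\ldots,\qquad x^*=\frac{\beta-\beta'}{s}=0.0905\ldots.
\]

\paragraph{Beliefs and Signals.}
A vertex is \emph{available} from its arrival to its deadline. The \emph{state} is the $0/1$ vector, indexed by the available vertices, whose ones are the matched vertices. After each deadline the algorithm draws a random signal. The \emph{belief} $\nu$ is the distribution of the state conditioned on all signals so far. The \emph{water-level} $x_v$ is the probability under $\nu$ that $v$ is matched. We call $v$ \emph{fresh} if $x_v=0$.

\begin{definition}[Potential]
Let $U(0)=0$, $U(1)=T$, and $U(x)=\min\{\beta+ax,\ \beta'+(a+s)x\}$ for $0<x<1$. The potential of a distribution $\nu$ of states is
\[
\Phi(\nu)=\sum_vU(x_v)-H(\nu).
\]
\end{definition}

The two lines in $U$ cross at $x^*$. The values at $0$ and $1$ lie below both lines, so $U$ is concave and lower semicontinuous on $[0,1]$. We write $\bar U$ for the concave function that equals $U$ on $[0,1)$ and has $\bar U(1)=a+\beta=U(1)+r$.

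A \emph{split} of $\nu$ is a finite convex combination $\nu=\sum_i\gamma_i\nu_i$ with all $\gamma_i>0$. Splits and signals are the same thing. If the algorithm, in state $y$, draws the signal $i$ with probability $\gamma_i\nu_i(y)/\nu(y)$, then it sees $i$ with probability $\gamma_i$ and the belief becomes $\nu_i$. Conversely, conditioning on any finite signal gives a split. Let $\Phi^*(\nu)$ be the infimum of $\sum_i\gamma_i\Phi(\nu_i)$ over all splits of $\nu$. We call $\nu$ \emph{stable} if $\Phi^*(\nu)=\Phi(\nu)$.

\begin{lemma}\label{lem:split}
Every $\nu$ has an optimal split, that is, one attaining $\Phi^*(\nu)$. All its parts are stable.
\end{lemma}
\begin{proof}
By Carath\'eodory's theorem it suffices to consider splits with a bounded number of parts. Allowing zero weights, these form a compact set on which the objective is lower semicontinuous. If a part of an optimal split were not stable, splitting it further would lower the objective.
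\end{proof}

\paragraph{Balanced Orders.}
Consider the deadline of $u$, and let $N$ be the set of its available neighbors $v$ with $x_v<1$. Let $\pi$ be a random order of $N$, independent of the state. To \emph{scan} $\pi$ means that $u$, if unmatched, is matched to the first unmatched vertex of $\pi$, if there is one. Let $x'_v$ be the probability, under the current belief, that $v$ is matched after the scan.

\begin{lemma}\label{lem:balanced}
If $N\neq\emptyset$, there are a distribution $\mathcal D$ of orders and a probability vector $(\lambda_v)_{v\in N}$ with the following properties.
\begin{enumerate}
\item If $v\in S\subseteq N$ and $\lambda(S)>0$, then $v$ is first among $S$ with probability $\lambda_v/\lambda(S)$.
\item If $\lambda_v>0$, then $x'_v=\min_{w\in N}x'_w$.
\end{enumerate}
We call such a distribution \emph{balanced}.
\end{lemma}
\begin{proof}
For a positive probability vector $\lambda$, let $\mathcal D_\lambda$ sort the vertices by independent exponential variables with rates $\lambda_v$. It has the first property, and it depends continuously on $\lambda$. For each integer $n\ge1$, map $\lambda$ to the probability vector proportional to $(e^{-nx'_v})_{v\in N}$, where $x'$ is computed from $\mathcal D_\lambda$. This is a continuous map from the compact convex set of probability vectors with all entries at least $e^{-n}/|N|$ to itself. By Brouwer's theorem it has a fixed point $\lambda^{(n)}$.

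Pass to a subsequence along which $\lambda^{(n)}\to\lambda$ and $\mathcal D_{\lambda^{(n)}}\to\mathcal D$. The first property holds in the limit. The levels converge too, as they are linear in the distribution of orders. If $x'_v>x'_w$ in the limit, then $\lambda^{(n)}_v/\lambda^{(n)}_w\to0$, so $\lambda_v=0$.
\end{proof}

\paragraph{The Algorithm.}
At its deadline, a vertex $u$ is \emph{wet} if $x_u\ge x^*$ and \emph{dry} otherwise. Its type determines three parameters, of which the last two appear only in the analysis:
\[
(J,\theta,b)=(15,\ 1,\ 0)\ \text{ if $u$ is wet},\qquad (J,\theta,b)=(20,\ \tfrac12,\ \beta)\ \text{ if $u$ is dry}.
\]

\begin{algorithm}[H]
\caption{The \ewf Algorithm}
\begin{algorithmic}
\State When a vertex arrives, add it to the belief $\nu$ as a fresh vertex.
\State When the deadline of $u$ is reached:
\State \quad Let $N$ be the set of available neighbors $v$ of $u$ with $x_v<1$.
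\State \quad \textbf{if} $x_u=1$ or $N=\emptyset$: do nothing. \Comment{empty step}
\State \quad \textbf{else if} $N$ has at least $J$ fresh vertices: \Comment{fresh step}
\State \quad\quad Fix $J$ of them. If $u$ is unmatched, match it to a uniformly random one of these.
\State \quad \textbf{else}: scan an order drawn from a balanced distribution. \Comment{balanced step}
\State \quad Let $\nu'$ be the distribution obtained from $\nu$ by applying this step and removing $u$.
\State \quad Draw the signal of an optimal split of $\nu'$, and replace $\nu$ by the resulting part $\nu^+$.
\State \quad Set $\alpha_u=L\cdot\one(\text{$u$ was matched in this step})+\Phi(\nu)-\Phi(\nu^+)$, with $\nu$ the old belief.
\end{algorithmic}
\end{algorithm}

The $J$ vertices, the balanced distribution and the split are chosen as functions of the belief, $u$ and $N$, and not of the actual state. By induction, $\nu$ is therefore the true conditional distribution of the state given the signals. Every belief is stable, by Lemma~\ref{lem:split} and because adding a fresh vertex changes neither $\Phi$ nor $\Phi^*$.

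\section{Competitive Ratio of \ewf on General Graphs}
\label{sec:ratio}

\begin{theorem}\label{thm:main}
\ewf is $0.57$-competitive for \fomp on general graphs, even against the optimal fractional matching.
\end{theorem}

In this section we establish the properties of the potential, and reduce the theorem to a statement about a single deadline.

\subsection{Properties of the Potential}

Let $c$ be the largest convex function on $[0,1]$ with $c\le U-h$. Since
\[
\Phi(\nu)=\sum_v\big(U(x_v)-h(x_v)\big)+\Big(\sum_vh(x_v)-H(\nu)\Big),
\]
the potential holds at least $c(x_v)$ for each vertex, plus the total correlation as a reserve.

To see what the reserve is for, consider a triangle. The first vertex to leave matches each of the other two with probability $1/2$. The edge between these two can never be used, and their levels give only $2c(1/2)\approx4.61<T$. Their total correlation is $\ln2\approx0.69$, which makes up the difference.

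For $0<y<1$, let
\[
t_y(x)=\beta+\ln(1-y)+\Big(a+\ln\frac y{1-y}\Big)x
\]
be the tangent at $y$ to the convex function $\beta+ax-h(x)$. Let $\chi(B)=\ln(1+e^B/355)$.

\begin{lemma}\label{lem:c}
The function $c$ has the following properties.
\begin{enumerate}
\item It is non-decreasing, $c(0)=0$, and $c(x)\ge2.98x$.
\item $c\ge t_y$ for all $y\in[0.1,\rho]$. In particular, $c(x)\ge\beta+Bx-\chi(B)$ for all $B\in[3.7,5.9]$.
\item $c(1)=T$, $c(\rho)<2.413$, and $c$ is linear on $[\rho,1]$ with slope greater than $5.94$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the inequality $h(x)+tx\le\ln(1+e^t)$, valid for all real $t$. It gives
\begin{equation}\label{eq:lines}
U(x)-h(x)\ \ge\ Bx+\min\big\{\beta-\ln(1+e^{B-a}),\ \beta'-\ln(1+0.8e^{B-a})\big\}\qquad(0<x<1).
\end{equation}
For $B=2.98$ both terms in the minimum are positive, so $c(x)\ge2.98x$. A non-negative convex function that vanishes at $0$ is non-decreasing.

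Now let $B$ be the slope of $t_y$, so that $e^{B-a}=y/(1-y)\ge1/9$. Then
\[
\ln\frac{1+e^{B-a}}{1+0.8e^{B-a}}\ge\ln\frac{50}{49}>0.0202=\beta-\beta',
\]
and the right-hand side of~\eqref{eq:lines} equals $t_y(x)$. At the endpoints, $t_y(0)=\beta+\ln(1-y)<0$ and $t_y(1)=a+\beta+\ln y\le T$. This proves the second property. Finally, $t_\rho$ agrees with $U-h$ at $\rho$ and at $1$, so $c=t_\rho$ on $[\rho,1]$. Its slope is $5.943\ldots$, and $t_\rho(\rho)=2.412\ldots$.
\end{proof}

Next we bound what signals can save. For a state $y$ and an order $\pi$ of a set $N$ of $k$ vertices, let $K(y,\pi)$ be the number of vertices before the first unmatched one, or $k$ if all are matched. For a non-decreasing $\psi:\{0,\dots,k\}\to\mathbb R$ with $\psi(0)=0$, let
\[
W(\psi)=1+\sum_{n=1}^k\rho^n\big(e^{\psi(n)}-e^{\psi(n-1)}\big).
\]

\begin{lemma}\label{lem:signal}
Let $X\sim\nu$, and let $\pi$ be a random order of $N$ independent of $X$. Then
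\[
\Phi^*(\nu)\ \le\ \sum_{v\in N}\bar U(x_v)+\sum_{v\notin N}U(x_v)-H(\nu)-\E\psi(K(X,\pi))+\ln W(\psi).
\]
\end{lemma}
\begin{proof}
Put $\delta_0=1$ and $\delta_n=e^{\psi(n)}-e^{\psi(n-1)}$. Given $K=K(X,\pi)$, draw $Q\in\{0,\dots,K\}$ with $\Pr[Q=n\mid X,\pi]=\delta_ne^{-\psi(K)}$. Consider the signal $(\pi,Q)$.

Conditioned on this signal, the first $Q$ vertices of $\pi$ have level $1$, where $U=\bar U-r$. Since $U$ and $\bar U$ are concave, the expected value of $\sum_vU$ after conditioning is at most
\[
\sum_{v\in N}\bar U(x_v)+\sum_{v\notin N}U(x_v)-r\E Q.
\]
The expected entropy drops by the mutual information $I(X;\pi,Q)=I(X;Q\mid\pi)$. Comparing with the fixed distribution $n\mapsto\delta_n\rho^n/W(\psi)$, we get
\[
I(X;Q\mid\pi)\le\E\ln\frac{\delta_Qe^{-\psi(K)}}{\delta_Q\rho^Q/W(\psi)}=r\E Q-\E\psi(K)+\ln W(\psi).
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{corollary}\label{cor:stable}
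In a stable belief, every water-level is at most $\rho$ or equal to $1$.
\end{corollary}
\begin{proof}
Suppose that $\rho<x_v<1$. Lemma~\ref{lem:signal} with $N=\{v\}$ and $\psi(1)=\varepsilon$ gives $\Phi^*(\nu)\le\Phi(\nu)-\varepsilon x_v+\ln(1+\rho(e^\varepsilon-1))$. This is less than $\Phi(\nu)$ for small $\varepsilon>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The following lemma is proved in Section~\ref{sec:step}.

\begin{lemma}\label{lem:step}
Condition on the signals drawn before the deadline of $u$. Let $x$ and $x'$ be the water-levels under $\nu$ and $\nu'$. Then
\begin{enumerate}
\item[(a)] $\E\alpha_u\ge c(x_u)$;
\item[(b)] $\E\alpha_u+c(x'_v)\ge T$ for every available neighbor $v$ of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The potential is zero at the beginning and at the end, and arrivals do not change it. Hence $\sum_u\alpha_u=L|M|$. By Lemma~\ref{lem:step}(a), $\E\alpha_u\ge0$ for every $u$.

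Fix an edge $(u,v)$, where $u$ has the earlier deadline. While $v$ is available, a matching step can only raise $x_v$, and a signal preserves its conditional expectation. Since $c$ is convex and non-decreasing, $\E c(x_v)$ never decreases. Lemma~\ref{lem:step}(a), applied at the deadline of $v$, therefore gives $\E\alpha_v\ge\E c(x'_v)$, where $x'_v$ is the level of $v$ right after the matching step of $u$. Together with Lemma~\ref{lem:step}(b) we obtain $\E\alpha_u+\E\alpha_v\ge T$. The theorem follows from Lemma~\ref{lem:pd}.
\end{proof}

\section{Lower Bound on the Gain at a Deadline}
\label{sec:step}

In this section we prove Lemma~\ref{lem:step}. All probabilities are conditioned on the earlier signals. Let $p=x_u$, $q=1-p$ and $k=|N|$. Let $(X_u,X)\sim\nu$ be the state before the step, and let $X'\sim\nu'$ be the state after it. Let $m_v=x'_v-x_v$ be the probability that $u$ is matched to $v$ in this step, and let $m=\sum_vm_v$. By definition,
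\begin{equation}\label{eq:alpha}
\E\alpha_u=Lm+\Phi(\nu)-\Phi^*(\nu')\ \ge\ Lm+\Phi(\nu)-\Phi(\nu').
\end{equation}

For $p<1$ we have
\begin{equation}\label{eq:type}
U(p)+p\ln\theta+aq+b\ \ge\ a+\beta.
\end{equation}
For a wet vertex this is an equality. For a dry vertex, concavity gives $U(p)\ge pU(x^*)/x^*=(a+\beta/x^*)p$, and $\beta/x^*>\ln2$.

\subsection{Empty Steps and Fresh Steps}
\label{sec:easy}

In an empty step, removing $u$ lowers the entropy by at most $h(p)$. So $\E\alpha_u\ge U(p)-h(p)\ge c(p)$. Either $p=1$ or all available neighbors have level $1$, so part (b) follows from $c(1)=T$.

In a fresh step, $X'$ determines $X_u$, $X$ and the chosen neighbor. Hence $H(X')=H(X_u,X)+q\ln J$. The sum of $U$ over the $J$ neighbors increases by at most $J\beta'+(a+s)q$. Since $L-a-s=a-\ln15$,
\[
\E\alpha_u\ \ge\ U(p)+aq+q\ln\frac J{15}-J\beta'.
\]
We apply~\eqref{eq:type}. If $u$ is wet, the right-hand side is $a+\beta-15\beta'>5.279$. If $u$ is dry, it is at least $a+\ln\frac43-20\beta'>5.283$. In both cases $\E\alpha_u\ge T$, which gives (a) and (b).

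\subsection{An Entropy Bound for Balanced Steps}

Now consider a balanced step, with $\mathcal D$ and $\lambda$ as in Lemma~\ref{lem:balanced}, and let $\ell=\min_{v\in N}x'_v$. Our main task is to prove
\begin{equation}\label{eq:goal}
\E\alpha_u+c(\ell)\ge T.
\end{equation}

For a state $y$, let $Y(y)=\sum_{v\in N}\lambda_vy_v$. For $v\in N$ with $y_v=1$, let $P_v(y)$ be the probability that, in $\pi\sim\mathcal D$, vertex $v$ precedes every vertex of $N$ that is unmatched in $y$. Let $\mu(y)=\sum_{v\in N:\,y_v=1}P_v(y)$. Then
\begin{equation}\label{eq:facts}
\E Y(X')=\ell,\qquad \mu(y)=\E_\pi K(y,\pi),\qquad P_v(y)=\frac{\lambda_v}{1-Y(y)+\lambda_v}\quad\text{if }Y(y)<1.
\end{equation}
Since $\lambda_v\le Y(y)$, we always have $P_v(y)\le Y(y)$.

The \emph{outcome} $O$ of the step is $\pass$ if $u$ was already matched, $\fail$ if $u$ stays unmatched, and otherwise the neighbor that $u$ takes. We will guess $O$ from $X'$.

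\begin{definition}[Marked, Full]
A state $y$ in the support of $X'$ is \emph{marked} by $v$ if $v\in N$ was fresh and $y_v=1$. It is \emph{full} if $y_v=1$ for all $v\in N$.
\end{definition}

If $X'$ is marked by $v$, then $O=v$. In an unmarked state we guess at random, using the following weights. Outcome $\pass$ has weight $\theta$, and outcome $\fail$ has weight $355$. A non-fresh neighbor $v$ has a weight $w_v(y)>0$, and a fresh neighbor has weight $12e^\varphi$; both are chosen later. Put $z(y)=\sum_{v\in N:\,y_v=1}w_v(y)P_v(y)$ for unmarked $y$, and
\[
Z(y)=\begin{cases}
e^b\cdot12e^{\varphi}P_v(y), &\text{if $y$ is marked by $v$},\\
e^b\big(\theta+355\cdot\one(y\text{ is full})+z(y)\big), &\text{if $y$ is unmarked}.
\end{cases}
\]

The weights have to pay for the part of $U$ that is steeper than $a$. For $v\in N$ let
\[
d_v=\bar U(x'_v)-\bar U(x_v)-am_v,\qquad\text{and}\qquad R=\sum_{v\text{ fresh}}(d_v-\varphi m_v).
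\]
We call the weights \emph{sufficient} if $\E\big[\one(O=v)\ln(w_v(X')/12)\big]\ge d_v$ for every non-fresh $v\in N$.

\begin{lemma}\label{lem:entropy}
Suppose that the weights are sufficient. Let $\psi$ be as in Lemma~\ref{lem:signal}, and let $\pi\sim\mathcal D$ be independent of $X'$. Then
\[
\E\alpha_u\ \ge\ a+\beta-R-\ln W(\psi)-\E\big[\ln Z(X')-\psi(K(X',\pi))\big].
\]
\end{lemma}
\begin{proof}
Set $P_\pass=P_\fail=1$, and let $w_O$ be the weight of the actual outcome. The probability of the actual outcome given $(X_u,X)$ is exactly $P_O(X')$, so $H(O\mid X_u,X)=-\E\ln P_O(X')$.

In each state $y$, the numbers $e^bw_oP_o(y)/Z(y)$ sum to at most one over the outcomes $o$ that are consistent with $y$. By Gibbs' inequality,
\[
H(O\mid X')\le-\E\ln\frac{e^bw_OP_O(X')}{Z(X')}.
\]
The tuples $(X_u,X,O)$ and $(X',O)$ determine each other. So the chain rule gives
\[
H(X')-H(X_u,X)=H(O\mid X_u,X)-H(O\mid X')\ \ge\ b+\E\ln w_O-\E\ln Z(X').
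\]
By sufficiency and the definition of $R$,
\[
\E\ln w_O\ \ge\ p\ln\theta+a(q-m)+m\ln12+\sum_{v\in N}d_v-R.
\]
Finally, \eqref{eq:alpha} and Lemma~\ref{lem:signal}, applied to $\nu'$, give
\[
\E\alpha_u\ge Lm+U(p)-am-\sum_{v\in N}d_v+H(X')-H(X_u,X)+\E\psi(K(X',\pi))-\ln W(\psi).
\]
Combine the last three displays. The terms in $m$ cancel because $L=2a-\ln12$, and~\eqref{eq:type} completes the proof.
\end{proof}

We will find numbers $C,B$ and an affine function $\Lambda$ of the state such that
\begin{equation}\label{eq:pointwise}
\E\Lambda(X')=C+B\ell,\qquad\text{and}\qquad \ln Z(y)\le\Lambda(y)+\E_\pi\psi(K(y,\pi))\ \text{ for all $y$ in the support of $X'$}.
\end{equation}
The second condition concerns one state at a time, so correlations play no further role. By Lemma~\ref{lem:entropy}, the goal~\eqref{eq:goal} then follows from
\begin{equation}\label{eq:budget}
C+B\ell+R-c(\ell)+\ln W(\psi)\ \le\ r.
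\end{equation}

We record bounds on $d_v$ and $R$. For a non-fresh $v$ we have $d_v=s(\min\{x'_v,x^*\}-x_v)^+$. As $x'_v\ge\ell$, this gives
\begin{equation}\label{eq:debt}
d_v\le sm_v,\qquad\text{and, if }\ell\ge x^*,\qquad d_v\le s\big(m_v-(\ell-x^*)\big)^+\quad\text{and}\quad d_v\le\frac{sx^*}{\ell}\,m_v.
\end{equation}
For a fresh $v$ we have $m_v\ge\ell$ and $d_v\le\min\{\beta,\beta'+sm_v\}$. There are at most $J-1$ fresh neighbors, and $m\le1$. So if $\varphi\ge s$, then $R$ is at most each of
\begin{equation}\label{eq:R}
R_1(\ell)=(J-1)\big(\beta'-(\varphi-s)\ell\big)^+,\qquad R_2(\ell)=\Big(s+\frac{\beta'}\ell-\varphi\Big)^+,\qquad R_3(\ell)=\Big(\frac\beta\ell-\varphi\Big)^+.
\end{equation}
All three are convex in $\ell$.

\subsection{Low Water-Levels or Many Neighbors}
\label{sec:many}

Our first choice of weights has parameters $\omega\in[12,15]$, $B\ge4.6$, $C$, and $n_0\in\{6,10\}$. Let
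\[
w_v(y)=\min\{\omega e^{P_v(y)},15\},\qquad \varphi=C+1-b+\ln\frac B{12},\qquad\Lambda(y)=C+B\,Y(y).
\]
Let $\psi_0(n)=(n-n_0)^+/10$. Set $\psi(n)=\psi_0(n)$ for $n<k$, and
\[
\psi(k)=\max\big\{\psi_0(k),\ b+\ln(\theta+355+15k)-C-B\big\}.
\]
Summing a geometric series, with $\rho<0.518$, gives
\begin{equation}\label{eq:W}
W(\psi)\le1+0.247\rho^{n_0+1}+\rho^k\Big(e^{b-C-B}(\theta+355+15k)-e^{\psi_0(k)}\Big)^+.
\end{equation}

\begin{lemma}\label{lem:sufficient}
These weights are sufficient if $\omega=15$, or if $\ln^2(15/\omega)\le4s(\ell-x^*)$. The latter holds for $\omega=13.7$ when $\ell\ge0.1$, for $\omega=12.76$ when $\ell\ge0.12$, and for $\omega=12$ when $\ell\ge0.147$.
\end{lemma}
\begin{proof}
Let $\tau=\ln(15/\omega)$, so that $\ln(w_v/12)=s-\tau+\min\{P_v,\tau\}\ge0$. Let $P=\Pr[O=v\mid X_u,X]$. It has mean $m_v$, and it equals $P_v(X')$ when $O=v$. Since $P\min\{P,\tau\}\ge\tau P-\tau^2/4$,
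\[
\E\big[\one(O=v)\ln(w_v(X')/12)\big]=(s-\tau)m_v+\E\big[P\min\{P,\tau\}\big]\ \ge\ \big(sm_v-\tau^2/4\big)^+.
\]
Now use~\eqref{eq:debt}. The three numerical cases are $0.0083<0.0084$, $0.0262<0.0263$ and $0.0498<0.0504$, with left sides rounded up and right sides rounded down.
\end{proof}

\begin{lemma}\label{lem:many}
Let $g(z)=b+\ln(\theta+z)-\frac{Bz}{z+\omega}$. If $g\le C$ on $[0,15n_0]$, then~\eqref{eq:pointwise} holds.
\end{lemma}
\begin{proof}
The mean of $\Lambda(X')$ is $C+B\ell$ by~\eqref{eq:facts}. Fix $y$, and omit it from the notation.

If $y$ is marked, then $P_v\le Y$ and $\ln Y\le BY-1-\ln B$ give $\ln Z\le C+BY$, by the choice of $\varphi$. If $y$ is unmarked and full, then $Y=1$, $K=k$ and $z\le15k$, so the claim follows from the choice of $\psi(k)$.

Otherwise $Z=e^b(\theta+z)$. If $Y<1$, then $P_ve^{P_v}\le P_v/(1-P_v)=\lambda_v/(1-Y)$, and so $z\le\omega Y/(1-Y)$. Thus $Y\ge z/(z+\omega)$, which is also true if $Y=1$. It follows that $\ln Z-BY\le g(z)$.

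For $z\ge90$, put $t=1/(\theta+z)$. As $B\omega\ge55.2$ and $(\theta+z)/(z+\omega)\ge90.5/105$,
\[
g'(z)=t-\frac{B\omega}{(z+\omega)^2}\le t-41t^2\le\frac1{164}<\frac1{150}.
\]
Therefore $g(z)\le C+(z-15n_0)^+/150$ for all $z\ge0$. Since $z\le15\mu$ and $\mu=\E_\pi K$, Jensen's inequality gives
\[
\ln Z-BY-C\le\psi_0(\mu)\le\E_\pi\psi_0(K)\le\E_\pi\psi(K).\qedhere
\]
\end{proof}

Appendix~\ref{app:low} lists parameters that satisfy Lemmas~\ref{lem:sufficient} and~\ref{lem:many} and inequality~\eqref{eq:budget} for every $\ell\le0.17$, every $k$, and both types of $u$.

Now suppose that $\ell\ge0.17$. From here on we will always have $\varphi\ge\beta/0.17$, so that $R\le0$, and $B\in[3.7,5.9]$. By Lemma~\ref{lem:c}, inequality~\eqref{eq:budget} then follows from
\begin{equation}\label{eq:budget2}
C+\chi(B)+\ln W(\psi)\ \le\ r+\beta=0.72211\ldots.
\end{equation}

Take $\omega=12$ and $n_0=6$, with $B$ and $C$ from Table~\ref{tab:many}. The derivative $g'(z)$ has the sign of the quadratic $(z+\omega)^2-B\omega(\theta+z)$. So the maximum of $g$ on $[0,15n_0]$ is attained at the smaller root $z_0$ or at $15n_0$, and the table shows that both values are at most $C$. In each row the bound~\eqref{eq:W} is largest for the smallest $k$. This proves~\eqref{eq:goal} for wet $u$ with $k\ge9$, and for dry $u$ with $k\ge5$.

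\begin{table}[H]
\centering
\begin{tabular}{cc|cc|cccc|ccc}
$u$ & $k$ & $B$ & $C$ & $z_0$ & $g(z_0)$ & $g(90)$ & $\varphi$ & $\chi(B)$ & $\ln W$ & LHS of~\eqref{eq:budget2}\\ \hline
wet & $\ge9$ & 4.6 & 0.467 & 3.168 & 0.4667 & 0.453 & 0.508 & 0.2471 & 0.0072 & 0.7213\\
dry & $\ge5$ & 5 & 0.322 & 3.509 & 0.3213 & 0.158 & 0.382 & 0.3493 & 0.0477 & 0.7190
\end{tabular}
\caption{Parameters for $\ell\ge0.17$ and many neighbors. In all tables of parameters, $z_0$ is approximate, $\varphi$ is rounded down, and the other computed entries are rounded up.}
\label{tab:many}
\end{table}

\subsection{Few Neighbors}
\label{sec:few}

Let $\ell\ge0.17$, and let $k\le8$ if $u$ is wet and $k\le4$ if $u$ is dry. Signals now save less in a full state. We make up for this by using the fact that $\mu$ is smaller when few neighbors are matched.

Let $w_v=13.52$ and $\varphi=\beta/0.17$. These weights are sufficient by the last bound in~\eqref{eq:debt}, since $\ln(13.52/12)>0.119>0.0202/0.17$. Let $A=\{v\in N:\lambda_v>0\}$, and let $j(y)$ be the number of vertices of $A$ that are matched in $y$. With $C,\sigma,B$ from Table~\ref{tab:few}, define
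\[
\Lambda(y)=C+\sigma j(y)+(B-\sigma|A|)\,Y(y).
\]
Set $\psi(n)=0$ for $n<k$, and $\psi(k)=\big(b+\ln(\theta+355+13.52k)-C-B\big)^+$. Then $W(\psi)=1+\rho^k(e^{\psi(k)}-1)$, and the last column of the table verifies~\eqref{eq:budget2}.

\begin{table}[H]
\centering
\begin{tabular}{cc|ccc|ccc}
$k$ & $u$ & $C$ & $\sigma$ & $B$ & $\chi(B)$ & $\ln W$ & LHS of~\eqref{eq:budget2}\\ \hline
1 & wet & 0 & 0.54 & 5.9 & 0.7072 & 0.0064 & 0.7136\\
1 & dry & $-0.2$ & 0.74 & 5.9 & 0.7072 & 0.1518 & 0.6590\\
2 & either & 0 & 0.54 & 5.55 & 0.5451 & 0.1460 & 0.6911\\
3 & either & 0.1 & 0.44 & 5.32 & 0.4548 & 0.1141 & 0.6689\\
4 & either & 0.25 & 0.29 & 5.16 & 0.3992 & 0.0664 & 0.7156\\
5 & wet & 0.364 & 0.15 & 4.75 & 0.2819 & 0.0561 & 0.7020\\
6 & wet & 0.434 & 0.08 & 4.48 & 0.2220 & 0.0419 & 0.6979\\
7 & wet & 0.434 & 0.08 & 4.56 & 0.2385 & 0.0204 & 0.6929\\
8 & wet & 0.434 & 0.08 & 4.64 & 0.2560 & 0.0099 & 0.6999
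\end{tabular}
\caption{Parameters for $\ell\ge0.17$ and few neighbors. Where either type is allowed, the dry type has the larger $W$.}
\label{tab:few}
\end{table}

\begin{lemma}\label{lem:few}
With these choices, \eqref{eq:pointwise} holds.
\end{lemma}
\begin{proof}
Every vertex of $A$ has level $\ell$ under $\nu'$, so $\E\Lambda(X')=C+B\ell$. Every row has $B\ge4+\sigma k$, so $\Lambda\ge C+\sigma j+4Y$. If $Y=1$, then $j=|A|$ and $\Lambda=C+B$.

Suppose that $y$ is marked by $v$. Then $0<P_v\le Y$, so $j\ge1$ and
\[
\ln Z\le b+\varphi+\ln(12Y)\le b+\varphi+\ln3-1+4Y\le b+0.476+4Y.
\]
This suffices, because every row has $C+\sigma\ge b+0.476$.

Suppose that $y$ is unmarked and $Y=1$. If $y$ is full, the claim follows from the choice of $\psi(k)$. Otherwise $\mu\le k-1\le7$, and $\ln Z\le\beta+\ln(1+7\cdot13.52)<4.7<C+B$.

Finally, suppose that $y$ is unmarked and $Y<1$, so that $j\le7$. If $j=0$, then $\mu=0$ and $\ln Z=b+\ln\theta\le C$. If $j\ge1$, then by~\eqref{eq:facts} and the concavity of $t\mapsto t/(1-Y+t)$,
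\[
\mu\le\mu_j(Y):=\frac{Y}{1-Y+Y/j}.
\]
Let $\xi_j=\max_{0\le Y\le1}\{\ln(1+13.52\mu_j(Y))-4Y\}$, which is non-decreasing in $j$. Appendix~\ref{app:xi} shows that $\xi_1<0.514$, $\xi_2<0.589$ and $\xi_7<0.670$.

For wet $u$ we have $\ln Z-4Y\le\xi_j$. The rows satisfy $C+\sigma\ge0.514$, $C+2\sigma\ge0.594$ and $C+3\sigma\ge0.674$, as required. For dry $u$ and $j=1$,
\[
\ln Z-4Y\le\beta+\ln3.38-1+\frac2{13.52}<0.43<C+\sigma.
\]
For dry $u$ and $j\ge2$, we have $\ln Z-4Y\le\beta+\xi_7<0.74<C+2\sigma$.
\end{proof}

This proves~\eqref{eq:goal} in all cases.

\subsection{Proof of Lemma~\ref{lem:step}}

By Section~\ref{sec:easy} we may assume that the step is balanced. For $v\in N$, part (b) follows from~\eqref{eq:goal}, as $x'_v\ge\ell$. Any other available neighbor has $c(x'_v)=T$, so for it (b) follows from (a).

It remains to prove (a). By~\eqref{eq:goal} we may assume that $T-c(\ell)<c(p)$. By Corollary~\ref{cor:stable}, $p\le\rho$ and $x_v\le\rho$ for all $v\in N$. Lemma~\ref{lem:c} gives $c(\ell)>T-c(\rho)>c(\rho)$. So $\ell>\rho$, and
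\[
5.94(1-\ell)\le T-c(\ell)<c(p)\le\min\{2.413,\ Tp\}.
\]
Hence $\ell>0.59$ and $\ell>q$. Every $v\in N$ has $m_v\ge\ell-\rho$, and thus
\[
m\ \ge\ k\ell\Big(1-\frac\rho\ell\Big)\ \ge\ 0.12\,kq.
\]

So $u$ is matched often, and a crude entropy bound is enough. Since $(X',O)$ determines $(X_u,X)$, and $h(t)\le t(1+\ln\frac1t)$,
\[
H(X_u,X)-H(X')\le H(O)\le h(p)+q\,h\Big(\frac mq\Big)+m\ln k\le h(p)+m\Big(1+\ln\frac{kq}m\Big)\le h(p)+3.13m.
\]
As $U$ is concave with $U(0)=0$, we have $U(x'_v)-U(x_v)\le m_vU(x'_v)/x'_v\le(a+0.11)m_v$. Since $L-a>3.38$, inequality~\eqref{eq:alpha} now gives
\[
\E\alpha_u\ \ge\ U(p)-h(p)+(L-a-0.11-3.13)\,m\ \ge\ c(p).
\]
This proves Lemma~\ref{lem:step}, and with it Theorem~\ref{thm:main}.\qed

\appendix

\section{Verification of the Remaining Numerical Inequalities}

\subsection{Water-Levels up to $0.17$}
\label{app:low}

We use the weights of Section~\ref{sec:many} with $n_0=10$ and the parameters in Table~\ref{tab:low}. Each row treats one type of $u$ and one interval $[\ell_0,\ell_1]$ of values of $\ell$, for all $k\ge1$.

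\begin{table}[H]
\centering
\small
\begin{tabular}{cc|ccc|ccc|cccc}
$u$ & $[\ell_0,\ell_1]$ & $\omega$ & $B$ & $C$ & $z_0$ & $g(z_0)$ & $\varphi$ & $i$ & $F(\ell_0)$ & $F(\ell_1)$ & $\ln W$\\ \hline
wet & $[0,0.07]$ & 15 & 11.5 & 0.04 & 0.369 & 0.0380 & 0.9974 & 1 & 0.6532 & 0.6364 & 0.0002\\
wet & $[0.07,0.1]$ & 15 & 7.2 & 0.262 & 1.530 & 0.2619 & 0.7511 & 2 & 0.6479 & 0.6559 & 0.0002\\
wet & $[0.1,0.12]$ & 13.7 & 6.2 & 0.31 & 1.845 & 0.3098 & 0.6496 & 3 & 0.6059 & 0.6523 & 0.0002\\
wet & $[0.12,0.147]$ & 12.76 & 5.7 & 0.327 & 1.992 & 0.3263 & 0.5825 & 3 & 0.6124 & 0.6552 & 0.0017\\
wet & $[0.147,0.17]$ & 12 & 5.7 & 0.287 & 1.774 & 0.2862 & 0.5425 & 3 & 0.6172 & 0.6497 & 0.0035\\ \hline
dry & $[0,0.07]$ & 15 & 20 & $-0.55$ & 0.278 & $-0.5509$ & 0.8968 & 1 & 0.2822 & 0.6414 & 0.0002\\
dry & $[0.07,0.12]$ & 15 & 9 & $-0.06$ & 1.522 & $-0.0609$ & 0.5883 & 2 & 0.6229 & 0.6183 & 0.0002\\
dry & $[0.12,0.17]$ & 12.76 & 6.2 & 0.15 & 2.408 & 0.1472 & 0.4256 & 3 & 0.6097 & 0.5977 & 0.0002
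\end{tabular}
\caption{Parameters for $\ell\le0.17$.}
\label{tab:low}
\end{table}

\paragraph{Hypotheses of the Lemmas.}
The weights are sufficient by Lemma~\ref{lem:sufficient}. For Lemma~\ref{lem:many} we must check $g\le C$ at $z=150$ and at the smaller root $z_0$ of $(z+\omega)^2=B\omega(\theta+z)$. The table lists $g(z_0)$, and in every row $g(150)\le5.09-\frac{10}{11}B<C$.

\paragraph{The Bound on $W$.}
The second term of~\eqref{eq:W} is less than $0.00018$. The third term vanishes for all $k$ whenever $C+B\ge6.35$, which covers every row but the fourth and the fifth. In the fourth row it is largest at $k=5$, where it is less than $0.0015$. In the fifth row it is largest at $k=4$, where it is less than $0.0033$.

\paragraph{Inequality~\eqref{eq:budget}.}
Let $t(\ell)=2.98\ell$ if $\ell_1=0.07$, and let $t=t_{\ell_1}$ otherwise. Then $c\ge t$ by Lemma~\ref{lem:c}. With $R_i$ from~\eqref{eq:R} and $i$ from the table, put
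\[
F(\ell)=C+B\ell+R_i(\ell)-t(\ell).
\]
This function is convex, so on $[\ell_0,\ell_1]$ the left-hand side of~\eqref{eq:budget} is at most $\max\{F(\ell_0),F(\ell_1)\}+\ln W$. In every row this is at most $0.6569<r$.

\subsection{The Constants $\xi_j$}
\label{app:xi}

Put $t=1-1/j$. The function maximized in the definition of $\xi_j$ is
\[
\ln\frac{1+(13.52-t)Y}{1-tY}-4Y.
\]
Its derivative has the sign of $3.38-(1+(13.52-t)Y)(1-tY)$. This expression is convex in $Y$ and positive at $Y=0$. So the maximum is attained at its smallest positive root $Y_0$ or at $Y=1$. The values, rounded up, are as follows.
\[
\begin{array}{c|ccc}
j & Y_0\ \text{(approx.)} & \text{value at }Y_0 & \text{value at }1\\ \hline
1 & 0.176 & 0.5138 & -1.32\\
2 & 0.214 & 0.5886 & -0.66\\
7 & 0.267 & 0.6692 & 0.57
\end{array}
\]

\end{document}
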